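\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\reg}{\mathsf{reg}}
\newcommand{\ba}{\mathsf{ba}}
\newcommand{\lb}{\mathsf{lb}}
\newcommand{\cl}{\mathsf{cl}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\lev}{\mathsf{lev}}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\bits}{\mathsf{bits}}
\newcommand{\OPT}{\mathsf{OPT}}

\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{example}{Example}

\begin{document}

\title{A Polynomial-Time Approximation Scheme for\\ Min-Max Regret Shortest Paths with Interval Lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the min-max regret shortest path problem, every edge has a length that is only known to lie in an interval. One looks for a path whose worst-case excess over the shortest path is minimal. The problem is strongly NP-hard. Since 2006, the best ratio known to be achievable in polynomial time has been $2$, obtained by taking the midpoints of the intervals.

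We give a deterministic polynomial-time approximation scheme for arbitrary directed and undirected graphs. No fully polynomial scheme exists unless P${}={}$NP, so this settles the approximability of the problem. The algorithm adapts an idea from regret minimization in game graphs: it stores the best alternative in the state, and solves an ordinary problem on the enlarged graph. Here the best alternative is a whole vector of distances. We show that for each fixed precision, $O(\log n)$ bits of information about this vector are enough.
\end{abstract}

\section{Introduction}

A route often has to be fixed before the travel times are known. When only a lower and an upper estimate are available for each edge, a standard criterion is \emph{regret}: the length of the chosen route, minus the length of the route that would have been best in hindsight. This defines a game. Player~1 selects a path from $s$ to $t$. Player~2 then selects a length in the interval of each edge, and Player~1 pays her regret.

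Consider for instance three parallel edges from $s$ to $t$, with intervals $[0,2]$, $[0,2]$ and $[1,1]$. If Player~1 takes the first edge, Player~2 gives it length $2$ and gives the second edge length $0$, so the regret is $2$. If she takes the third edge, the regret is only $1$. Yet the three intervals have the same midpoint. Kasperski and Zieli\'nski~\cite{KZ06} proved that a shortest path for the midpoints never has more than twice the optimal regret, and the example shows that this analysis is tight. Finding the optimum is NP-hard~\cite{AL04,Z04}. To our knowledge it has remained open whether any ratio below $2$ can be achieved in polynomial time, and whether there is an approximation scheme. See the surveys~\cite{ABV09,KZ16} for background.

Our starting point is the work of Filiot, Le Gall and Raskin~\cite{FLR10} on regret in turn-based games on graphs. They observe that the adversary should cooperate everywhere off the actual play. The regret is then determined by the cost of the play and by the \emph{best alternative} that was passed over. By recording this value in the positions, they obtain a \emph{graph of best alternatives}, on which regret minimization is a plain min-max problem.

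In their games, an alternative that has left the play is independent of it from then on, so one number has to be recorded. With interval lengths, an alternative may rejoin the chosen path, and it then pays the same length on every shared edge. One has to record, for each vertex, how soon an alternative can reach it. There can be exponentially many such vectors, and our task is to compress them.

\paragraph{Contributions}
For every $\varepsilon\in(0,1]$, we compute a path of regret at most $(1+\varepsilon)$ times the optimum in time $(|G|/\varepsilon)^{O(1/\varepsilon^4)}$, where $|G|$ is the size of the input in bits (Theorem~\ref{thm:main}). The graph may be directed or undirected and may contain cycles.

We first define a graph of best alternatives whose states hold \emph{sketches}. A sketch is a set of statements of the form ``no alternative reaches $b$ before time $\alpha$''. Every run of this graph yields a path together with a valid bound on its regret (Section~\ref{sec:graph}).

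We then show that a near-optimal path can be assembled in the order in which the alternatives reach its edges, with $O(1/\varepsilon)$ disconnected parts at any moment (Section~\ref{sec:structure}).

Finally we show that short sketches suffice (Section~\ref{sec:short}). If the bounds are allowed to degrade slowly, old parts of the path need only be remembered coarsely. This leaves logarithmically many vertices to store, which is still too much for polynomial time. However, each stored vertex may be chosen from a set of interchangeable vertices, and it can be named relative to those stored at the next coarser scale. The lengths of these names telescope on average, and the few moments at which they are too long can be skipped.

\paragraph{Related works}
Min-max regret optimization is developed in~\cite{KY97}, and the interval shortest path problem in~\cite{KPY01}. Better guarantees than $2$ are known in special cases. There is a fully polynomial scheme for series-parallel graphs~\cite{KZ07}, and there are exact algorithms for instances close to trivial ones~\cite{EMS07}. The bounds of~\cite{CG15,GS17} improve on $2$ instance by instance, but not in the worst case. The optimal \emph{randomized} choice of a path can be computed in polynomial time~\cite{MJC15}, but this is a different objective. Recent work on interval uncertainty gives approximation frameworks for hard nominal problems~\cite{GMP20,KMN26} and general complexity results~\cite{GOW26}. When the scenarios are given as an explicit list, no constant ratio is achievable under standard assumptions~\cite{KZ09}.

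Besides~\cite{FLR10}, we borrow several ideas. Lemma~\ref{lem:mid} is the exchange argument of~\cite{KZ06}. Dynamic programming over solutions with few crossings is familiar from~\cite{A98}. Remembering the past at geometrically decreasing resolution comes from exponential histograms~\cite{DGIM02}. Representing a set by its first element in a random order is min-wise hashing~\cite{BCFM00}, and telescoping sums of volume ratios are used in~\cite{FRT04}. The analysis of the algorithm is self-contained.

\emph{Four routine proofs are deferred to the Appendix.}

\section{Interval-Weighted Graphs and Regret}\label{sec:prelim}

\paragraph{Instances}
An \emph{instance} is a directed graph $G=(V,E)$ with a source $s$, a target $t$ reachable from $s$, and integers $0\le \ell(e)\le u(e)$ for each edge $e$. Parallel edges are allowed. The \emph{width} of $e$ is $w(e)=u(e)-\ell(e)$. A walk may repeat vertices and a path may not. We identify a path with its set of edges. Edge functions are extended to sets and walks by summation, with multiplicities for walks.

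A \emph{scenario} is a function $c$ with $\ell\le c\le u$, and $d_c(x,y)\in[0,+\infty]$ is the associated distance. For $F\subseteq E$, the scenario $c_F$ equals $u$ on $F$ and $\ell$ elsewhere. For every path $Q$ and all $F,F'\subseteq E$,
\begin{equation}\label{eq:width}
c_{F'}(Q)\ \ge\ c_F(Q)-w(F\setminus F').
\end{equation}

\paragraph{Regret}
The regret of an $s$--$t$ path $P$ is $\reg(P)=\max_c\,(c(P)-d_c(s,t))$, and $\OPT$ is the least regret of such a path. The \emph{best alternative} to a set of edges $F$ at a vertex $y$ is
$$\ba_F(y)=d_{c_F}(s,y).$$
It can only increase when $F$ grows. The first part of the next proposition is classical~\cite{KPY01}.

\begin{proposition}\label{prop:reg}
Every $s$--$t$ path $P$ satisfies $\reg(P)=u(P)-\ba_P(t)$. For an $s$--$t$ walk $W$, define $\reg(W)=u(W)-\ba_W(t)$. Then every $s$--$t$ path $P$ made of edges of $W$ has $\reg(P)\le\reg(W)$.
\end{proposition}

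\begin{proof}
For any scenario $c$ and any $s$--$t$ path $Q$,
$$c(P)-c(Q)\le u(P\setminus Q)-\ell(Q\setminus P)=u(P)-c_P(Q),$$
with equality for $c=c_P$. This proves the first claim. For the second, $u(W)\ge u(P)+w(W\setminus P)$, while $\ba_W(t)\le\ba_P(t)+w(W\setminus P)$ by~(\ref{eq:width}).
\end{proof}

A \emph{midpoint path} is a shortest path between its ends for the lengths $\ell+u$.

\begin{lemma}\label{lem:mid}
Let $P$ be a path and $M$ a midpoint path with the same ends. Then
$$u(M)-u(P)+w(P\setminus M)\ \le\ u(P)-c_P(M).$$
In particular, a midpoint path from $s$ to $t$ has regret at most $2\,\OPT$.
\end{lemma}

\begin{proof}
Let $A=P\setminus M$ and $B=M\setminus P$. The left side is $u(B)-\ell(A)$ and the right side is $u(A)-\ell(B)$. The inequality thus says that $(\ell+u)(B)\le(\ell+u)(A)$, which holds by the choice of $M$. If $P$ is an optimal $s$--$t$ path, the right side is at most $\OPT$. By~(\ref{eq:width}), $\reg(M)$ is at most $\reg(P)$ plus the left side.
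\end{proof}

\begin{example}
Take two edges $e_1,e_2$ from $s$ to $x$ with intervals $[0,4]$ and $[3,3]$, an edge from $x$ to $t$ with interval $[0,0]$, and an edge from $s$ to $t$ with interval $[0,10]$. As paths from $s$ to $x$, the edges $e_1$ and $e_2$ have regrets $1$ and $3$. As paths to $t$, their extensions have regrets $4$ and $3$, and the direct edge has regret $10$. The optimal path therefore starts with a prefix that is not optimal. A dynamic program has to know something about the alternatives.
\end{example}

\paragraph{Normal instances}
Fix an integer $K\ge 21$, which controls the precision, and let $n=\max(K,|V|+|E|)$. All constants hidden in $O(\cdot)$ are absolute. An instance is \emph{normal} if:
\begin{itemize}
\item every vertex is reachable from $s$;
\item exactly one edge is incident with $s$ and exactly one with $t$, and these two edges are distinct and have interval $[0,0]$;
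\item $\OPT\le (K+1)n$.
\end{itemize}

\begin{lemma}\label{lem:normal}
Suppose that on normal instances we can find a path of regret at most $\OPT+(17\,\OPT+4n)/K$. Then, with polynomial overhead, we can find a path of regret at most $(1+23/K)\OPT$ on every directed or undirected instance.
\end{lemma}

From now on $G$ is normal. We enlarge it so that the regret of a path can be spread over many small steps. Let $H=2(K+1)n$.

\begin{definition}\label{def:ext}
The \emph{extension} $G^+$ has the vertices of $G$ and, for each edge $e=(x,y)$ of $G$:
\begin{itemize}
\item a new vertex $h_e$ and a \emph{main edge} $(x,h_e)$, also denoted by $e$, with the interval of $e$;
\item for each $z\in V$ reachable from $y$, including $z=y$, a \emph{link} from $h_e$ to $z$. This is a path with $H$ new inner vertices. Its first $H$ edges have interval $[0,0]$, and its last edge has interval $[d_u(y,z),d_u(y,z)]$.
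\end{itemize}
The vertex $h_e$ and the inner vertices of its links are \emph{private} to $e$. The source of $G^+$ is $s$. Its target is $h_e$, where $e$ is the edge of $G$ entering $t$.
\end{definition}

The vertex set $V^+$ of $G^+$ has size $O(n^4)$, and only main edges have positive width.

\begin{lemma}\label{lem:ext}
From a source-to-target walk $W^+$ of $G^+$, one can compute in polynomial time an $s$--$t$ path of $G$ of regret at most $\reg(W^+)$.
\end{lemma}

Unless stated otherwise, we now work in $G^+$ and write $t$ for its target. The symbol $\OPT$ still refers to $G$.

\section{The Graph of Best Alternatives}\label{sec:graph}

In this section we describe the graph on which the algorithm computes a shortest path. It depends on a set of sketches. The results of this section hold for any such set, and we choose it only in Section~\ref{sec:short}.

\paragraph{Sketches}
A \emph{landmark} is a pair $(b,\alpha)\in V^+\times\mathbb Q$. It stands for the claim that the best alternative at $b$ is at least $\alpha$. A \emph{sketch} is a finite set $\sigma$ of landmarks that contains $(s,0)$.

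A claim about $b$ also constrains every vertex $z$ from which $b$ is reachable, because an alternative could continue from $z$ to $b$. We set
$$\lb_\sigma(z)=\max\{\alpha-d_u(z,b)\mid (b,\alpha)\in\sigma\}.$$
Now suppose that Player~1 adds a set of edges $F$ to her path. For a walk $Q=z_0\dots z_k$ with $z_0=s$, let
$$\val(Q)=\max_{0\le i\le k}\big(\lb_\sigma(z_i)+c_F(z_i\dots z_k)\big).$$
The \emph{closure} $\cl_{\sigma,F}(y)$ is the minimum of $\val(Q)$ over the walks from $s$ to $y$.

\begin{proposition}\label{prop:cl}
Write $\cl$ for $\cl_{\sigma,F}$.
\begin{itemize}
\item[$(i)$] The minimum defining $\cl(y)$ is attained by a path, and is computable in polynomial time.
\item[$(ii)$] For all $y,z$, we have $\lb_\sigma(y)\le\cl(y)\le\cl(z)+d_u(z,y)$.
\item[$(iii)$] Let $F'\supseteq F$, and suppose that $\ba_{F'}(b)\ge\alpha-\Theta$ for all $(b,\alpha)\in\sigma$. Then $\ba_{F'}(y)\ge\cl(y)-\Theta$ for all $y$.
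\end{itemize}
\end{proposition}

\paragraph{States and transitions}
Player~1 builds her walk in several parts, which she joins later. A \emph{skeleton} is a list of at most $K+1$ pairs of vertices, giving the ends of these parts. For all $x,y$ with $y$ reachable from $x$, fix a $u$-shortest path and a midpoint path from $x$ to $y$. A \emph{piece} is one of these paths or a single edge.

A list of pieces \emph{transforms} a skeleton $\kappa$ into $\kappa'$ if the following holds. Given one walk for each pair of $\kappa$, these walks and the pieces can be concatenated, each being used exactly once, into one walk for each pair of $\kappa'$. This property depends only on the end vertices.

\begin{definition}\label{def:graph}
Let $\mathcal S$ be a finite set of sketches containing $\{(s,0)\}$. The \emph{graph of best alternatives} $\mathcal G(\mathcal S)$ is defined as follows.
\begin{itemize}
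\item A state is a pair $(\kappa,\sigma)$ of a skeleton and a sketch of $\mathcal S$. The initial state has the empty skeleton and the sketch $\{(s,0)\}$. A state is final if its skeleton is the single pair $(s,t)$.
\item A transition from $(\kappa,\sigma)$ to $(\kappa',\sigma')$ is a list of at most $8(K+1)$ pieces that transforms $\kappa$ into $\kappa'$.
\item If $F$ is the set of edges of these pieces, the \emph{penalty} of the transition is
$$\max\Big(0,\ \max_{(b,\alpha)\in\sigma'}\big(\alpha-\cl_{\sigma,F}(b)\big)\Big).$$
Its \emph{weight} is the total $u$-length of the pieces plus the penalty.
\end{itemize}
A \emph{run} leads from the initial state to a final state $(\kappa,\sigma)$. Its \emph{cost} is its total weight minus $\lb_\sigma(t)$.
\end{definition}

\begin{lemma}\label{lem:sound}
A run of cost $C$ yields an $s$--$t$ walk $W$ with $\reg(W)\le C$.
\end{lemma}

\begin{proof}
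Carry out the concatenations along the run. After any prefix of the run, let $\sigma$ be the current sketch, $F'$ the set of edges used so far, and $\Theta$ the sum of the penalties so far. We claim that $\ba_{F'}(b)\ge\alpha-\Theta$ for all $(b,\alpha)\in\sigma$.

This is clear initially. It remains true when the edges of the next transition are added to $F'$, since $\ba$ is monotone. Proposition~\ref{prop:cl}$(iii)$ and the definition of the penalty then give the claim for the next sketch.

At the end we have a single $s$--$t$ walk $W$, and $u(W)+\Theta$ is the total weight. For each $(b,\alpha)\in\sigma$ we have $\ba_W(t)\ge\ba_W(b)-d_u(t,b)\ge\alpha-d_u(t,b)-\Theta$. So $\ba_W(t)\ge\lb_\sigma(t)-\Theta$, and $\reg(W)\le C$.
\end{proof}

There are $n^{O(K)}$ skeletons and $n^{O(K)}$ lists of pieces. Whether a list transforms one skeleton into another can be tested by brute force in time $K^{O(K)}$. Weights are nonnegative, so Dijkstra's algorithm finds a run of least cost. With Lemma~\ref{lem:ext} we obtain:

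\begin{theorem}\label{thm:alg}
In time $n^{O(K)}$ times a polynomial in the bit sizes of $G$ and $\mathcal S$, one can compute a path of $G$ whose regret is at most the cost of every run of $\mathcal G(\mathcal S)$.
\end{theorem}

\section{Structure of Near-Optimal Paths}\label{sec:structure}

It remains to exhibit a cheap run. Here we construct the path that this run follows and the order in which it is assembled. These objects are used in the analysis only.

\subsection{The reference path}

Let $\beta$ be an integer function on vertices and $g$ an integer. An edge $(x,y)$ \emph{climbs over} $g$ if $\beta(x)<g\le\beta(y)$, and \emph{descends over} $g$ if $\beta(y)<g\le\beta(x)$. Along a path, climbs and descents over $g$ alternate.

Let $P$ be a path of $G^+$ and $X$ a set of main edges of $P$. An \emph{$X$-block} is a maximal subpath of $P$ that starts and ends with an edge of $X$ and has no main edge outside $X$.

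\begin{lemma}\label{lem:ref}
There are an $s$--$t$ path $P$ of $G^+$, with set of main edges $U$, and a function $\pi:V^+\to\mathbb Z$ with $\pi(s)=0$, such that:
\begin{itemize}
\item[$(i)$] Every edge $e=(x,y)$ of $G^+$ satisfies $\pi(y)-\pi(x)\le c_U(e)$.
\item[$(ii)$] Each link of $P$ has a \emph{slack} $\rho\in\{0,\dots,H\}$, and $\pi$ drops by one along each of its first $\rho$ edges. On every other edge $e$ of $P$, it increases by $u(e)$. The total slack is $R=u(P)-\pi(t)\le(1+1/K)\OPT$.
\item[$(iii)$] Let $\lev(f)$ be the value of $\pi$ at the tail of $f$. The edges of $U$ can be numbered $f_1,\dots,f_r$ by nondecreasing $\lev$, with $f_1$ the first and $f_r$ the last edge of $P$, so that for each $i$ there are at most $K+1$ $\{f_1,\dots,f_i\}$-blocks.
\end{itemize}
\end{lemma}

\begin{proof}
We start in $G$. Let $P^*$ be an optimal path and $\beta=\ba_{P^*}$. The numbers $u(e)-\beta(y)+\beta(x)$, for $e=(x,y)\in P^*$, are nonnegative and sum to $\OPT$. Each is at least the number of integers over which $e$ descends.

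Call $g\in\{1,\dots,\beta(t)\}$ \emph{heavy} if $P^*$ climbs over it more than $K$ times. Then $P^*$ descends over it at least $K$ times, so at most $\OPT/K$ integers are heavy. For $y\in V$, let $\pi(y)$ be the number of non-heavy $g\in\{1,\dots,\beta(t)\}$ with $g\le\beta(y)$. Then:
\begin{itemize}
\item $0=\pi(s)\le\pi(y)\le\pi(t)$ for all $y$, and $\pi(t)\ge\beta(t)-\OPT/K$;
\item $\pi(y)-\pi(x)\le\max(0,\beta(y)-\beta(x))\le c_{P^*}(e)$ for every edge $e=(x,y)$;
\item with respect to $\pi$, the path $P^*$ climbs over each integer at most $K$ times.
\end{itemize}
Let $U$ consist of the first and last edges of $P^*$ and of all edges $e=(x,y)$ with $\pi(y)-\pi(x)>\ell(e)$. Then $U\subseteq P^*$, and the inequality in $(i)$ holds on $G$.

The path $P$ takes the main edges of $U$ in the order of $P^*$, and joins each to the tail of the next by a link. Clearly $u(P)\le u(P^*)$. If $f=(x,y)\in U$ and the next edge of $U$ has tail $z$, the slack of their link is
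$$\rho=\pi(x)+u(f)+d_u(y,z)-\pi(z)\ \ge\ 0.$$
The last edge has length $0$ and $\pi$ takes the same value at its two ends. The slacks therefore sum to $u(P)-\pi(t)\le u(P^*)-\beta(t)+\OPT/K=(1+1/K)\OPT\le H$.

Extend $\pi$ to $G^+$ by $\pi(h_e)=\pi(x)+c_U(e)$ for each edge $e=(x,y)$. On the $j$-th inner vertex of a link of $P$ leaving $h_e$, set $\pi=\pi(h_e)-\min(j,\rho)$. On the inner vertices of the other links leaving $h_e$, set $\pi=\pi(h_e)$. This gives $(ii)$. For $(i)$, only the last edges of the other links need checking, and there $\pi(z)\le\pi(y)+d_u(y,z)\le\pi(h_e)+d_u(y,z)$.

The first edge has the least possible level and the last edge the greatest, so a numbering by level as in $(iii)$ exists. For $i=r$ there is one block. Let $i<r$ and $g=\lev(f_i)+1$. Each block ends with an edge $f_a$, $a\le i$, and the next main edge of $P$ is some $f_b$ with $b>i$. Suppose $b\ne r$. In $G$, the function $\pi$ increases strictly along $f_b$, so it is at least $g$ at the head of $f_b$. It is less than $g$ at the tail of $f_a$. Hence the part of $P^*$ from $f_a$ to $f_b$ climbs over $g$. These parts are edge-disjoint for different blocks. So at most $K$ blocks have $b\ne r$, and at most one has $b=r$.
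\end{proof}

We fix $P$, $U$ and $\pi$. From now on, climbing and descending refer to $\pi$. Note that $\pi(y)\le\pi(h_f)$ whenever $y$ is private to $f$, by $(i)$.

\subsection{Assembling the reference path}

We give each edge $f_i$ an integer \emph{date} $T_i$. Let $T_1=0$, and let $T_{i+1}-T_i$ be the sum of three terms:
\begin{itemize}
\item the constant $1$;
\item the slacks of the links of $P$ that join $f_i$ with some $f_j$, $j>i$, in either direction;
\item the number of integers in $(\lev(f_i),\lev(f_{i+1})]$ over which $P$ descends.
\end{itemize}
The path $P$ makes $R$ descents in total. So $T=T_r$ satisfies
\begin{equation}\label{eq:T}
1\ \le\ T\ \le\ n+2R\ \le\ n+4\,\OPT .
\end{equation}

For an integer $\tau\in[-1,T]$, let $U_\tau=\{f_i\mid T_i\le\tau\}$ and $\tau^+=\max(\tau,0)$. Let $\kappa_\tau$ be the skeleton that lists the ends of the $U_\tau$-blocks, and $u_\tau$ the total $u$-length of these blocks. Thus $\kappa_{-1}$ is empty, $\kappa_T$ is the single pair $(s,t)$, and $u_T=u(P)$.

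The run will maintain the lower bounds given by $\pi$, up to an error that grows by $1/K$ per unit of time.

\begin{definition}
A sketch $\sigma$ \emph{covers} $\tau$ if $\lb_\sigma(h_f)\ge\pi(h_f)-\tau^+/K$ for all $f\in U_\tau$.
\end{definition}

The next lemma says that advancing by one unit of time loses nothing, and that each unit skipped loses $O(K)$.

\begin{lemma}\label{lem:step}
Let $-1\le\tau<\tau'\le T$ and let $\sigma$ cover $\tau$. There are a list of at most $8(K+1)$ pieces that transforms $\kappa_\tau$ into $\kappa_{\tau'}$, with edge set $F$ and total $u$-length $L$, and a number $\lambda\ge0$, such that:
\begin{itemize}
\item[$(i)$] $L+\lambda\ \le\ u_{\tau'}-u_\tau+2(K+1)(\tau'-\tau-1)$;
\item[$(ii)$] $\cl_{\sigma,F}(y)\ge\pi(y)-\tau^+/K-\lambda$ for every vertex $y$ private to an edge of $U_{\tau'}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X=U_{\tau'}\setminus U_\tau$. Each $X$-block either directly follows a $U_\tau$-block or begins a $U_{\tau'}$-block. So there are at most $2(K+1)$ $X$-blocks.

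Write each $X$-block as a possibly empty path $B$ followed by its last edge. Take as pieces this last edge and the fixed midpoint path $M_B$ with the ends of $B$. For each link of $P$ between an edge of $X$ and an edge of $U_\tau$, take also the fixed $u$-shortest path with the same ends. This makes at most four pieces per $X$-block, and they transform $\kappa_\tau$ into $\kappa_{\tau'}$. Let $\lambda=\sum_B w(B\setminus M_B)$, so that $w(X\setminus F)\le\lambda$.

\smallskip\noindent$(i)$ By Lemma~\ref{lem:mid},
$$L+\lambda\ \le\ u_{\tau'}-u_\tau+\sum_B\big(u(B)-c_B(M_B)\big).$$
It suffices to bound each term of the sum by $\tau'-\tau-1$. Let $B$ go from $x$ to $z$. Both are tails of edges of $X$. We have $u(B)=\pi(z)-\pi(x)+\rho_B$, where $\rho_B$ is the total slack of the links of $B$.

Let $k$ be the number of integers in $(\pi(x),\pi(z)]$ over which $P$ descends, and let $g$ be any other integer in this interval. Then $P$ climbs over $g$ exactly once, and it does so inside $B$. The path $M_B$ also climbs over $g$, by an edge $e$ which therefore is not in $U\setminus B$. For such an edge, $c_B(e)\ge c_U(e)$, and $c_U(e)$ is at least the number of integers over which $e$ climbs. Hence $c_B(M_B)\ge\pi(z)-\pi(x)-k$, and
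$$u(B)-c_B(M_B)\ \le\ \rho_B+k.$$
Write $X=\{f_i,\dots,f_j\}$. The slacks in $\rho_B$ and the integers counted by $k$ all contribute to $T_j-T_i$. So $\rho_B+k\le T_j-T_i\le\tau'-\tau-1$.

\smallskip\noindent$(ii)$ Let $y$ be private to $f\in U_{\tau'}$, and let $Q$ be a path from $s$ to $y$. Its last main edge is $f$. If $f\in U_\tau$, then $\val(Q)\ge\lb_\sigma(h_f)\ge\pi(y)-\tau^+/K$, and we are done.

Suppose that $f\in X$. Consider the longest prefix of $Q$ with no edge in $U\setminus U_{\tau'}$, and let $y'$ be its end. Let $z$ be the head of the last edge of $U_\tau$ on this prefix, or $s$ if there is none. Then $\lb_\sigma(z)\ge\pi(z)-\tau^+/K$. Let $Y$ consist of $f$ and the edges of $Q$ between $z$ and $y'$. All edges of $Y$ come after $z$ on $Q$, and $Y\cap U\subseteq X$. Therefore
$$\val(Q)\ \ge\ \lb_\sigma(z)+c_F(Y)\ \ge\ \pi(z)-\tau^+/K+c_U(Y)-\lambda.$$
It remains to see that $c_U(Y)\ge\pi(y)-\pi(z)$. If $y'=y$, this is Lemma~\ref{lem:ref}$(i)$. Otherwise $y'$ precedes $f$ on $Q$ and is the tail of an edge of $U$ with a later date than $f$. Then $\pi(y')\ge\lev(f)$, and
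$$c_U(Y)\ \ge\ \pi(y')-\pi(z)+u(f)\ \ge\ \pi(h_f)-\pi(z)\ \ge\ \pi(y)-\pi(z).\qedhere$$
\end{proof}

\section{Regret Minimization with Short Sketches}\label{sec:short}

We now define a sketch $\sigma_\tau$ for each time $\tau$. We show that these sketches can follow one another in a run, and then that most of them have short descriptions.

\subsection{Positions, lenses and cells}

For vertices $x,y$, let
$$\delta(x,y)=d_u(x,y)+\pi(x)-\pi(y).$$
This function satisfies the triangle inequality, and it is nonnegative by Lemma~\ref{lem:ref}$(i)$.

\paragraph{Positions}
We lay $P$ out on the integers. Each position $p$ receives a vertex $v_p$ and a time $\theta_p$. The edge $f_1$ is placed at position $0$. Suppose that $f_a$ is placed at $p$ and is followed on $P$ by a link of slack $\rho$ and then by $f_b$. Then $f_b$ is placed at $p+|T_a-T_b|$. For $0\le j<|T_a-T_b|$:
\begin{itemize}
\item $v_{p+j}$ is the vertex reached from $h_{f_a}$ after $\min(j,\rho)$ edges of the link;
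\item $\theta_{p+j}$ is the integer at distance $j$ from $T_a$ in the direction of $T_b$.
\end{itemize}
The last edge is placed at some position $N$, with $v_N=t$ and $\theta_N=T$. We extend both sequences to $\mathbb Z$ by making them constant before $0$ and after $N$.

The dates were chosen so that $|T_a-T_b|>\rho$. By Lemma~\ref{lem:ref}$(ii)$ we get $\delta(v_p,v_{p+1})\le1$ for all $p$. Hence, for $p\le q$,
\begin{equation}\label{eq:lip}
\delta(v_p,v_q)\le q-p\qquad\text{and}\qquad|\theta_p-\theta_q|\le q-p .
\end{equation}
The sequence $\theta$ moves between $\tau$ and $\tau+1$ once for each link that joins an edge of $U_\tau$ with an edge outside $U_\tau$. There are at most two such links per $U_\tau$-block, so $N\le2(K+1)T$.

\paragraph{Lenses}
For $p\le q$, the \emph{lens}
$$\Lambda[p,q]=\{z\in V^+\mid \delta(v_p,z)+\delta(z,v_q)\le2(q-p)\}$$
collects the vertices that can stand in for this part of $P$. It contains $v_p$. If $[p,q]\subseteq[p',q']$, then by~(\ref{eq:lip}), for every $z$,
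\begin{equation}\label{eq:grow}
\delta(v_{p'},z)+\delta(z,v_{q'})\ \le\ \delta(v_p,z)+\delta(z,v_q)+(q'-p')-(q-p).
\end{equation}
In particular $\Lambda[p,q]\subseteq\Lambda[p',q']$.

\paragraph{Cells}
Let $m_0\ge4$ be the least power of two greater than $N$. Thus $m_0=O(KT)$. A \emph{cell} is an integer interval $J=[p,p+m)\subseteq[0,m_0)$, where the length $m=|J|\ge4$ is a power of two that divides $p$. The cells form a binary tree with root $[0,m_0)$.

Fix a linear order $\prec$ on $V^+$, to be chosen in Lemma~\ref{lem:total}. For a cell $J=[p,p+m)$, define:
\begin{itemize}
\item $a_J$, the $\prec$-least vertex of $A_J=\Lambda[p-2m,p-m]$;
\item $b_J$, the $\prec$-least vertex of $B_J=\Lambda[p+2m,p+3m]$;
\item its date $\theta_J=\theta_p+3m$;
\item $\alpha_J$, the largest multiple of $m$ that is at most $\pi(b_J)-\theta_J/K-2m$.
\end{itemize}
The landmark $(b_J,\alpha_J)$ will summarize $J$. The vertex $a_J$ is used only for naming other vertices.

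The cell $J$ is \emph{open} at time $\tau$ if
$$\min_{q\in J}\theta_q\ \le\ \tau\ \le\ \max_{q\in J}\theta_q+10Km .$$
The root is open at all times in $[0,T]$, and the parent of an open cell is open. Let $\mathcal T_\tau$ be the tree formed by the root and the children of the cells open at $\tau$. A cell $J$ is \emph{active} at $\tau$ if it belongs to $\mathcal T_\tau$, some edge of $U$ is placed in it, and $\theta_J\le\tau$.

\begin{definition}\label{def:sketch}
Let $\sigma_{-1}=\{(s,0)\}$. For $0\le\tau\le T$, the sketch $\sigma_\tau$ consists of $(s,0)$ and of:
\begin{itemize}
\item the \emph{exact landmarks} $(h_{f_i},\,\pi(h_{f_i})-T_i/K)$, for all $i$ with $\tau-40K-3\le T_i\le\tau$;
\item the landmarks $(b_J,\alpha_J)$, for all cells $J$ active at $\tau$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:cover}
The sketch $\sigma_\tau$ covers $\tau$.
\end{lemma}

\begin{proof}
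Let $f_i\in U_\tau$ be placed at $q$, so that $v_q=h_{f_i}$ and $\theta_q=T_i\le\tau$. If the cell of length $4$ containing $q$ is open at $\tau$, then $\tau\le T_i+3+40K$. The exact landmark of $f_i$ is then in $\sigma_\tau$, which suffices.

Otherwise let $J=[p,p+m)$ be the largest cell that contains $q$ and is not open. Its parent is open, so $J\in\mathcal T_\tau$. Since $J$ is not open and $\theta_q\le\tau$,
$$\tau\ >\ \theta_p+10Km\ \ge\ \theta_J+7Km .$$
So $J$ is active. We have $\delta(v_q,b_J)\le\delta(v_q,v_{p+2m})+\delta(v_{p+2m},b_J)\le4m$, and $\alpha_J\ge\pi(b_J)-\theta_J/K-3m$. Therefore
$$\lb_{\sigma_\tau}(v_q)\ \ge\ \alpha_J-d_u(v_q,b_J)\ \ge\ \pi(v_q)-\theta_J/K-7m\ \ge\ \pi(v_q)-\tau/K.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:trans}
Let $-1\le\tau<\tau'\le T$, and let $\sigma'\subseteq\sigma_{\tau'}$ be a sketch. If $\sigma_\tau,\sigma'\in\mathcal S$, then $\mathcal G(\mathcal S)$ has a transition from $(\kappa_\tau,\sigma_\tau)$ to $(\kappa_{\tau'},\sigma')$ of weight at most
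$$u_{\tau'}-u_\tau+2(K+1)(\tau'-\tau-1).$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cover} we may apply Lemma~\ref{lem:step} to $\sigma_\tau$. Write $\cl$ for $\cl_{\sigma_\tau,F}$. It suffices to show that the penalty is at most $\lambda$, that is, that $\cl(b)\ge\alpha-\lambda$ for all $(b,\alpha)\in\sigma_{\tau'}$. By Proposition~\ref{prop:cl}$(ii)$, this holds for every landmark that is already in $\sigma_\tau$, including $(s,0)$.

Consider the exact landmark of $f_i$. If $T_i\le\tau$, it is in $\sigma_\tau$. Otherwise $T_i\ge\tau^+$, and Lemma~\ref{lem:step}$(ii)$ gives the inequality.

Consider a cell $J=[p,p+m)$ active at $\tau'$. Suppose first that $\theta_J\le\tau$. If $J$ is not the root, its parent is open at $\tau'$. The parent contains $p$ and $\theta_p\le\tau<\tau'$, so it is also open at $\tau$. Hence $J$ is active at $\tau$, and its landmark is in $\sigma_\tau$.

Suppose now that $\theta_J>\tau$, and let $v=v_{p+3m}$. Some edge of $U$ is placed in $J$, so $v$ is private to an edge placed in $[p,p+3m]$. By~(\ref{eq:lip}), the date of that edge is at most $\theta_J\le\tau'$. Lemma~\ref{lem:step}$(ii)$ thus gives $\cl(v)\ge\pi(v)-\theta_J/K-\lambda$. Since $\delta(b_J,v)\le2m$, Proposition~\ref{prop:cl}$(ii)$ yields
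$$\cl(b_J)\ \ge\ \cl(v)-d_u(b_J,v)\ \ge\ \pi(b_J)-2m-\theta_J/K-\lambda\ \ge\ \alpha_J-\lambda.\qedhere$$
\end{proof}

\subsection{Encoding the sketches}

The algorithm knows neither $P$ nor $\pi$, so it cannot compute lenses. It can, however, compute a good approximation of them from the vertices of the parent cell. For a cell $J$ of length $m$ with parent $J'$, let
$$Z_J=\{z\in V^+\mid d_u(a_{J'},z)+d_u(z,b_{J'})\le d_u(a_{J'},b_{J'})+20m\}.$$

\begin{lemma}\label{lem:sandwich}
Let $J=[p,p+m)$ have parent $J'$. Then $\delta(b_J,b_{J'})\le20m$, and for every $q\in[p-2m,p+3m]$,
$$A_J\cup B_J\ \subseteq\ Z_J\ \subseteq\ \Lambda[q-32m,q+32m].$$
\end{lemma}

\begin{proof}
Let $J'=[p',p'+2m)$, so that $p-m\le p'\le p$. Write $a=a_{J'}$ and $b=b_{J'}$. By their definition, each of
$$\delta(v_{p'-4m},a),\qquad\delta(a,v_{p'-2m}),\qquad\delta(v_{p'+4m},b),\qquad\delta(b,v_{p'+6m})$$
is at most $4m$. Every $z\in A_J\cup B_J$ lies in $\Lambda[p'-2m,p'+4m]$, so
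$$\delta(a,z)+\delta(z,b)\ \le\ 4m+12m+4m\ =\ 20m .$$
Taking $z=b_J$ gives $\delta(b_J,b)\le20m$ and $\delta(a,b)\le20m$. The values of $\pi$ cancel in the condition defining $Z_J$, which is thus equivalent to $\delta(a,z)+\delta(z,b)\le\delta(a,b)+20m$. Since $\delta(a,b)\ge0$, the first inclusion follows.

If $z\in Z_J$, then $\delta(a,z)+\delta(z,b)\le40m$, and so $\delta(v_{p'-4m},z)+\delta(z,v_{p'+6m})\le48m$. The interval $[q-32m,q+32m]$ contains $[p'-4m,p'+6m]$ and is longer by $54m$. As $48m+54m\le128m$, the second inclusion follows from~(\ref{eq:grow}).
\end{proof}

For $z\in Z\subseteq V^+$, let $\rk_Z(z)$ be the number of elements of $Z$ that are $\preceq z$. For a cell $J$ other than the root, set
$$\bits(J)=1+\log_2\rk_{Z_J}(a_J)+\log_2\rk_{Z_J}(b_J).$$

We use orders that have short descriptions. Fix a prime $\mathfrak p$ with $|V^+|\le\mathfrak p\le2|V^+|$, and name the vertices by distinct residues modulo $\mathfrak p$. Each pair $(i,j)$ of residues defines a \emph{hash order}, which sorts the vertices $z$ by $(iz+j)\bmod\mathfrak p$ and breaks ties by name.

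\begin{lemma}\label{lem:code}
There is a polynomial-time decoder, which depends only on $G^+$ and $K$, with the following property. If $\prec$ is a hash order and $0\le\tau\le T$, then the decoder outputs $\sigma_\tau$ on some bit string of length
$$O\Big(K\log n+\sum_{J\in\mathcal T_\tau,\ J\text{ not the root}}\bits(J)\Big).$$
It also outputs $\sigma_{-1}$ and $\sigma^*=\{(s,0),(t,\pi(t)-T/K)\}$ on strings of length $O(\log n)$.
\end{lemma}

\begin{proof}
We write integers in a prefix-free code that uses $O(1+\log(1+|k|))$ bits for $k$.

The string starts with the exact landmarks. There are at most $40K+4$ of them, since dates are distinct integers. A landmark $(b,\alpha)$ is given by $b$ and by the integer $K(\alpha-d_u(s,b))$. We have $d_u(s,b)-\pi(b)=\delta(s,b)\le N$, because $b$ is some $v_q$ and $\delta(s,v_0)=0$. As $N,T\le n^{O(1)}$, each landmark takes $O(\log n)$ bits. The string may stop here, which takes care of $\sigma_{-1}$ and $\sigma^*$.

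Next come the hash order, the length $m_0$, and the values $a_J,b_J,\alpha_J$ of the root. The last of these is coded as above, using $\delta(s,b_J)\le N+2m_0$. This takes $O(\log n)$ bits.

Finally we list $\mathcal T_\tau$ in depth-first order. For each cell, two flags tell whether it has children in $\mathcal T_\tau$ and whether it is active. For a cell $J$ of length $m$ with parent $J'$, the decoder already knows $m$, $a_{J'}$, $b_{J'}$ and $\alpha_{J'}$, so it can compute $Z_J$. We give it the ranks of $a_J$ and $b_J$ in $Z_J$, and the integer
$$\frac{\alpha_J}{m}-\Big\lfloor\frac{\alpha_{J'}-d_u(b_J,b_{J'})}{m}\Big\rfloor .$$
This integer is $O(1)$. Indeed, by the definition of $\alpha_J$ and $\alpha_{J'}$,
$$\alpha_J-\alpha_{J'}+d_u(b_J,b_{J'})=\delta(b_J,b_{J'})+(\theta_{J'}-\theta_J)/K+O(m).$$
The first term is at most $20m$ by Lemma~\ref{lem:sandwich}, and $|\theta_{J'}-\theta_J|\le4m$ by~(\ref{eq:lip}). So $J$ takes $O(\bits(J))$ bits.
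\end{proof}

\begin{lemma}\label{lem:hash}
Let $\emptyset\ne A\subseteq Z\subseteq V^+$ be fixed sets, and let $a$ be the least element of $A$ in a uniformly random hash order. Then $\mathbb E[\log_2\rk_Z(a)]\le\log_2(|Z|/|A|)+11$.
\end{lemma}

A single name may need $\log n$ bits. The next lemma shows that the names at all scales together need only $O(\log n)$ bits per position.

\begin{lemma}\label{lem:total}
For some hash order, $\sum_J|J|\cdot\bits(J)=O(m_0\log n)$, where the sum is over all cells other than the root.
\end{lemma}

\begin{proof}
We bound the expectation for a random hash order. Lenses do not depend on the order. For a position $q$ and a power of two $m\ge4$, let
$$\nu(q,m)=\log_2\frac{|\Lambda[q-32m,\,q+32m]|}{|\Lambda[q-m/4,\,q+m/4]|}\ \ge\ 0 .$$
The two radii differ by the factor $2^7$. So for fixed $q$ the sum over the possible cell lengths $m$ telescopes, and
$$\sum_m\nu(q,m)\ \le\ 7\log_2|V^+| .$$

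Let $J=[p,p+m)$ be a cell other than the root, and let $I_J=[p-2m+m/4,\ p-m-m/4)$. This interval contains $m/2$ positions. For $q\in I_J$, the set $A_J$ contains $\Lambda[q-m/4,q+m/4]$. By Lemma~\ref{lem:sandwich}, $Z_J$ is contained in the fixed set $Z=\Lambda[q-32m,q+32m]$, so $\rk_{Z_J}(a_J)\le\rk_Z(a_J)$. Lemma~\ref{lem:hash}, applied to $A_J$ and $Z$, gives $\mathbb E[\log_2\rk_{Z_J}(a_J)]\le\nu(q,m)+11$. Averaging over $q\in I_J$,
$$m\cdot\mathbb E[\log_2\rk_{Z_J}(a_J)]\ \le\ 11m+2\sum_{q\in I_J}\nu(q,m).$$
For fixed $m$, the intervals $I_J$ are disjoint and lie in $[-m_0,2m_0)$. The cells of each length have total length $m_0$, and there are $O(\log n)$ lengths. Summing over all $J$ therefore gives
$$O(m_0\log n)+2\cdot3m_0\cdot7\log_2|V^+|\ =\ O(m_0\log n).$$
The same computation applies to $b_J$, with $I_J$ shifted by $4m$. The constant term of $\bits(J)$ contributes another $O(m_0\log n)$.
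\end{proof}

We fix such an order. A cell $J$ other than the root belongs to $\mathcal T_\tau$ only while its parent is open. By~(\ref{eq:lip}), this happens for at most $(20K+2)|J|$ values of $\tau$. By Lemmas~\ref{lem:code} and~\ref{lem:total}, the sketches $\sigma_0,\dots,\sigma_{T-1}$ have codes of total length
$$O(KT\log n+Km_0\log n)\ =\ O(K^2T\log n).$$
Markov's inequality now gives the following.

\begin{proposition}\label{prop:S}
There is an absolute constant $C_0$ with the following property. Let $\mathcal S$ be the set of sketches that the decoder outputs on strings of length at most $C_0K^4\log n$. Then $\mathcal S$ contains $\sigma_{-1}$ and $\sigma^*$, and it contains $\sigma_\tau$ for all but at most $T/K^2$ times $\tau\in[0,T)$.
\end{proposition}

\subsection{The approximation scheme}

The set $\mathcal S$ of Proposition~\ref{prop:S} has $n^{O(K^4)}$ elements. It is computed by trying all strings and discarding the malformed ones. This requires no knowledge of $P$, of $\pi$, or of the right hash order.

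\begin{lemma}\label{lem:run}
The graph $\mathcal G(\mathcal S)$ has a run of cost at most $\OPT+(17\,\OPT+4n)/K$.
\end{lemma}

\begin{proof}
Start from $(\kappa_{-1},\sigma_{-1})$. Visit in increasing order the states $(\kappa_\tau,\sigma_\tau)$ with $0\le\tau<T$ and $\sigma_\tau\in\mathcal S$. End in $(\kappa_T,\sigma^*)$. Since $\sigma^*\subseteq\sigma_T$, Lemma~\ref{lem:trans} provides all the transitions.

The terms $u_{\tau'}-u_\tau$ sum to $u(P)$. The terms $\tau'-\tau-1$ sum to the number of skipped times, which is at most $T/K^2$. Finally $\lb_{\sigma^*}(t)\ge\pi(t)-T/K$. The cost is therefore at most
$$u(P)+\frac{2(K+1)T}{K^2}-\pi(t)+\frac TK\ \le\ R+\frac{4T}{K}.$$
We conclude with $R\le(1+1/K)\OPT$ and~(\ref{eq:T}).
\end{proof}

Combining Theorem~\ref{thm:alg}, Lemma~\ref{lem:run} and Lemma~\ref{lem:normal} with $K=\lceil23/\varepsilon\rceil$, we obtain:

\begin{theorem}\label{thm:main}
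Given a directed or undirected graph $G$ with nonnegative integer interval lengths, vertices $s,t$, and $\varepsilon\in(0,1]$, an $s$--$t$ path of regret at most $(1+\varepsilon)\OPT$ can be computed deterministically in time $(|G|/\varepsilon)^{O(1/\varepsilon^4)}$.
\end{theorem}

Averbakh and Lebedev~\cite{AL04} proved that computing $\OPT$ is NP-hard even when all interval bounds belong to $\{0,1\}$. On such instances $\OPT$ is an integer of size at most $|E|$, so precision $\varepsilon=1/(|E|+1)$ gives an exact solution. Hence the running time cannot be made polynomial in both $|G|$ and $1/\varepsilon$ unless P${}={}$NP.

\section{Conclusion}

The min-max regret shortest path problem with interval lengths has a polynomial-time approximation scheme, and no fully polynomial one unless P${}={}$NP. As in game graphs, regret becomes an ordinary path cost once the best alternative is part of the state. The new point is that a logarithmic number of bits describes the best alternative well enough at almost every step.

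The scheme is of theoretical interest, and we have not tried to reduce its exponent. Two questions remain. Is there a scheme with running time $f(\varepsilon)\,|G|^{O(1)}$? Is there a practical algorithm with a ratio below $2$?

\begin{thebibliography}{99}
\small

\bibitem{ABV09} H.~Aissi, C.~Bazgan, and D.~Vanderpooten. Min-max and min-max regret versions of combinatorial optimization problems: A survey. \emph{European J. Oper. Res.}, 197(2):427--438, 2009.

\bibitem{A98} S.~Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. \emph{J. ACM}, 45(5):753--782, 1998.

\bibitem{AL04} I.~Averbakh and V.~Lebedev. Interval data minmax regret network optimization problems. \emph{Discrete Appl. Math.}, 138(3):289--301, 2004.

\bibitem{BCFM00} A.~Z. Broder, M.~Charikar, A.~M. Frieze, and M.~Mitzenmacher. Min-wise independent permutations. \emph{J. Comput. Syst. Sci.}, 60(3):630--659, 2000.

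\bibitem{CG15} A.~Chassein and M.~Goerigk. A new bound for the midpoint solution in minmax regret optimization with an application to the robust shortest path problem. \emph{European J. Oper. Res.}, 244(3):739--747, 2015.

\bibitem{DGIM02} M.~Datar, A.~Gionis, P.~Indyk, and R.~Motwani. Maintaining stream statistics over sliding windows. \emph{SIAM J. Comput.}, 31(6):1794--1813, 2002.

\bibitem{EMS07} B.~Escoffier, J.~Monnot, and O.~Spanjaard. Some tractable instances of interval data minmax regret problems: bounded distance from triviality. Cahier du LAMSADE 265, 2007.

\bibitem{FRT04} J.~Fakcharoenphol, S.~Rao, and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{J. Comput. Syst. Sci.}, 69(3):485--497, 2004.

\bibitem{FLR10} E.~Filiot, T.~Le Gall, and J.-F. Raskin. Iterated regret minimization in game graphs. In \emph{MFCS}, 2010.

\bibitem{GMP20} A.~Ganesh, B.~M. Maggs, and D.~Panigrahi. Robust algorithms for TSP and Steiner tree. In \emph{ICALP}, 2020. arXiv:2005.08137.

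\bibitem{GS17} H.~Gilbert and O.~Spanjaard. A double oracle approach to minmax regret optimization problems with interval data. \emph{European J. Oper. Res.}, 2017. arXiv:1602.01764.

\bibitem{GOW26} C.~Gr\"une, J.~B. Orlin, and L.~Wulf. Linear objective problems: A complexity framework for bilevel optimization. arXiv:2611.11375, 2026.

\bibitem{KPY01} O.~E. Kara\c{s}an, M.~\c{C}. P{\i}nar, and H.~Yaman. The robust shortest path problem with interval data. Technical report, Bilkent University, 2001.

\bibitem{KZ06} A.~Kasperski and P.~Zieli\'nski. An approximation algorithm for interval data minmax regret combinatorial optimization problems. \emph{Inform. Process. Lett.}, 97(5):177--180, 2006.

\bibitem{KZ07} A.~Kasperski and P.~Zieli\'nski. On the existence of an FPTAS for minmax regret combinatorial optimization problems with interval data. \emph{Oper. Res. Lett.}, 35(4):525--532, 2007.

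\bibitem{KZ09} A.~Kasperski and P.~Zieli\'nski. On the approximability of minmax (regret) network optimization problems. \emph{Inform. Process. Lett.}, 2009. arXiv:0804.0396.

\bibitem{KZ16} A.~Kasperski and P.~Zieli\'nski. Robust discrete optimization under discrete and interval uncertainty: A survey. In \emph{Robustness Analysis in Decision Aiding, Optimization, and Analytics}. Springer, 2016.

\bibitem{KMN26} R.~Klasing, T.~M\"omke, and \'E.~Naquin. A reusable framework for robust approximation algorithms in the interval uncertainty model. arXiv:2609.11621, 2026.

\bibitem{KY97} P.~Kouvelis and G.~Yu. \emph{Robust Discrete Optimization and Its Applications}. Kluwer, 1997.

\bibitem{MJC15} A.~Mastin, P.~Jaillet, and S.~Chin. Randomized minmax regret for combinatorial optimization under uncertainty. In \emph{ISAAC}, 2015.

\bibitem{Z04} P.~Zieli\'nski. The computational complexity of the relative robust shortest path problem with interval data. \emph{European J. Oper. Res.}, 158(3):570--576, 2004.

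\end{thebibliography}

\section{Appendix}

\subsection{Missing Proofs of Section~\ref{sec:prelim}}

\paragraph{Lemma~\ref{lem:normal}}
\begin{proof}
Replace each undirected edge $\{x,y\}$ by a directed edge $(e^-,e^+)$ between two new vertices, with the same interval. Add the four edges $(x,e^-)$, $(y,e^-)$, $(e^+,x)$, $(e^+,y)$ with interval $[0,0]$. The $s$--$t$ paths of the two graphs correspond to each other and have the same length in every scenario. So we may assume that the graph is directed.

Delete the vertices unreachable from $s$. Attach a new source and a new target by edges with interval $[0,0]$. Regrets are unchanged, and the first two conditions of normality hold.

Let $R_0$ be the regret of a midpoint path, computed by Proposition~\ref{prop:reg}. If $R_0=0$, return this path. Otherwise let $\eta=R_0/(Kn)$. By Lemma~\ref{lem:mid},
$$\OPT/K\ \le\ n\eta\ \le\ 2\,\OPT/K .$$
Replace the bounds by $\ell'=\lfloor\ell/\eta\rfloor$ and $u'=\lfloor u/\eta\rfloor$, and use primes for the new instance. For every path $Q$ and every $F$, we have $0\le c_F(Q)-\eta\,c'_F(Q)\le n\eta$. By Proposition~\ref{prop:reg}, $|\reg(P)-\eta\,\reg'(P)|\le n\eta$ for every $s$--$t$ path $P$. Hence $\OPT'\le\OPT/\eta+n\le(K+1)n$, and the new instance is normal.

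The path found for the new instance has, in the original one, regret at most
$$(\OPT+n\eta)\Big(1+\frac{17}K\Big)+\frac{4n\eta}K+n\eta\ =\ \OPT\Big(1+\frac{17}K\Big)+n\eta\Big(2+\frac{21}K\Big).$$
Since $K\ge21$ and $n\eta\le2\,\OPT/K$, this is at most $(1+23/K)\OPT$.
\end{proof}

\paragraph{Lemma~\ref{lem:ext}}
\begin{proof}
A source-to-target walk of $G^+$ alternates main edges and complete links. Map it to an $s$--$t$ walk of $G$ by replacing each link by a $u$-shortest path between the corresponding vertices. This preserves the $u$-length, and does not increase the $c_F$-length for any $F\subseteq E$. Conversely, every $s$--$t$ path of $G$ lifts to $G^+$ with the same $c_F$-length, using the links with $z=y$. So the best alternative to $F$ at the target is the same in both graphs.

Let $W$ be the image of $W^+$. It has the same $u$-length and contains all main edges of $W^+$, so $\reg(W)\le\reg(W^+)$. By Proposition~\ref{prop:reg}, any $s$--$t$ path made of edges of $W$ will do.
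\end{proof}

\subsection{Missing Proofs of Section~\ref{sec:graph}}

\paragraph{Proposition~\ref{prop:cl}}
\begin{proof}
If an edge $e=(z,y)$ is appended to a walk $Q$, then
$$\val(Qe)=\max\big(\val(Q)+c_F(e),\ \lb_\sigma(y)\big).$$

$(i)$ This expression is nondecreasing in $\val(Q)$, and it is at least $\val(Q)$. So removing a cycle never increases the value of a walk, and the minimum is attained by a path. It is computed by $|V^+|$ rounds of Bellman--Ford relaxation with this formula, starting from the value $\lb_\sigma(s)$ at $s$.

$(ii)$ The first inequality is the term $i=k$ in the definition of $\val$. For an edge $e=(z,y)$, the triangle inequality gives $\lb_\sigma(y)\le\lb_\sigma(z)+u(e)\le\cl(z)+u(e)$. The formula above then gives $\cl(y)\le\cl(z)+u(e)$. Apply this along a $u$-shortest path.

$(iii)$ For all $z$ and all $(b,\alpha)\in\sigma$ we have $\ba_{F'}(b)\le\ba_{F'}(z)+d_u(z,b)$. So $\ba_{F'}(z)\ge\lb_\sigma(z)-\Theta$. Let $Q=z_0\dots z_k$ be a $c_{F'}$-shortest path from $s$ to $y$. For each $i$,
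$$\ba_{F'}(y)=\ba_{F'}(z_i)+c_{F'}(z_i\dots z_k)\ \ge\ \lb_\sigma(z_i)+c_F(z_i\dots z_k)-\Theta .$$
Hence $\ba_{F'}(y)\ge\val(Q)-\Theta\ge\cl(y)-\Theta$.
\end{proof}

\subsection{Missing Proofs of Section~\ref{sec:short}}

\paragraph{Lemma~\ref{lem:hash}}
\begin{proof}
The values $(iz+j)\bmod\mathfrak p$ are uniform and pairwise independent. We claim that for every real $\gamma\ge1$,
$$\Pr\big[\rk_Z(a)>\gamma^2|Z|/|A|\big]\ \le\ 3/\gamma .$$
If $\gamma>|A|$, the probability is $0$. Otherwise let $S$ be the set of vertices whose hash value is less than $\lceil\mathfrak p\gamma/|A|\rceil$. Each vertex belongs to $S$ with the same probability $\mu$, and $\gamma/|A|\le\mu\le2\gamma/|A|$ because $\mathfrak p\ge|A|$.

By Chebyshev's inequality, $A\cap S$ is empty with probability at most $1/(\mu|A|)\le1/\gamma$. If it is not empty, then $\rk_Z(a)\le|Z\cap S|$, since $S$ is an initial segment of the order. By Markov's inequality, $|Z\cap S|>\gamma^2|Z|/|A|$ with probability at most $\mu|A|/\gamma^2\le2/\gamma$. This proves the claim. Finally,
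$$\mathbb E\Big[\log_2\frac{\rk_Z(a)\,|A|}{|Z|}\Big]\ \le\ \sum_{k\ge0}\Pr\Big[\frac{\rk_Z(a)\,|A|}{|Z|}>2^k\Big]\ \le\ \sum_{k\ge0}3\cdot2^{-k/2}\ <\ 11 .\qedhere$$
\end{proof}

\end{document}
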